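\documentclass[12pt]{article}

\usepackage{fullpage}
\usepackage{amssymb,amsfonts,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\usepackage{algorithm}
\usepackage{algpseudocode}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{{\mathbb E}}
\newcommand{\seq}{\subseteq}
\newcommand{\ceil}[1]{{\lceil#1\rceil}}
\newcommand{\dist}{{\sf distance}}
\newcommand{\poly}{{\rm poly}}
\newcommand{\vc}{{\sf vc}}
\newcommand{\tg}{{\sf tag}}
\newcommand{\pr}{{\sf par}}
\newcommand{\G}{{\mathcal G}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\title{An $s^{1/2+o(1)}$ Queries Adaptive Tester\\ for $s$-Term Monotone DNFs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that being an $s$-term monotone DNF can be tested with far fewer than $s$ queries.
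Our adaptive tester makes $\sqrt{s}\cdot 2^{O(\sqrt{\log s\,\log(1/\eps)})}\cdot\poly(1/\eps)$ queries,
whatever the number of variables. The best previous bound was $\widetilde{O}(s/\eps)$.
We also show that no such saving is possible once negations are allowed:
testing $s$-term DNFs with $\eps=1/\poly(\log s)$ requires $s/\poly(\log s)$ queries.
The previous lower bounds in this range were polylogarithmic.
\end{abstract}

\section{Introduction}\label{sec:intro}

A function $f:\{0,1\}^n\to\{0,1\}$ is an \emph{$s$-term DNF} if it is an OR of at most $s$
conjunctions of literals. It is an \emph{$s$-term monotone DNF} if this can be done without negated variables.
A tester for either class queries $f$, accepts members of the class, and rejects functions that are
$\eps$-far from the class, each with probability at least $2/3$.
The question we address is whether the number of queries has to grow linearly with $s$.
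We show that it does not for monotone DNFs. For general DNFs it does, up to logarithmic factors,
for every tester whose dependence on $1/\eps$ is polynomial.

The problem goes back to Parnas, Ron and Samorodnitsky~\cite{PRS}, who tested $s$-term monotone DNFs with
$\widetilde{O}(s^2/\eps)$ queries. Diakonikolas et al.~\cite{DLMORSW} gave the first tester for general $s$-term DNFs,
with $\widetilde{O}(s^4/\eps^2)$ queries. Chakraborty, Garc\'ia-Soriano and Matsliah~\cite{CGM} brought
both bounds down to $\widetilde{O}(s/\eps^2)$, and the best known bound is due to Bshouty.

\begin{theorem}[Testing DNFs~\cite{Bshouty}]\label{thm:bshouty}
For all $s$ and $\eps>0$, the class of $s$-term DNFs and the class of $s$-term monotone DNFs
can each be tested with $\widetilde{O}(s/\eps)$ adaptive queries.
\end{theorem}

The known lower bounds are exponentially smaller. For $s$-term DNFs the bound is $\Omega(\log s)$~\cite{DLMORSW,BBM},
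alongside the generic bound $\Omega(1/\eps)$. To our knowledge, neither class was known to have a tester with $o(s)$ queries,
and neither was known to require more than $\poly(\log s,1/\eps)$ queries.

All the testers above build a global picture of the function: they either list its terms or locate all of its
important variables. There may be $s$ objects of either kind, so a tester that goes below $s$ queries
has to reach its decision while most of the formula remains unseen.

\subsection{Our results}\label{sec:results}

Our main result is the following.

\begin{theorem}\label{thm:upper}
For all $s\geq 2$ and $\eps\in(0,1/2]$ there is an adaptive algorithm that, given $f:\{0,1\}^n\to\{0,1\}$, makes
\[
\sqrt{s}\cdot 2^{O\left(\sqrt{\log s\,\log(1/\eps)}\right)}\cdot\poly(1/\eps)
\]
queries to $f$. It accepts with probability at least $0.9$ if $f$ is an $s$-term monotone DNF,
and rejects with probability at least $0.9$ if $f$ is $\eps$-far from every $s$-term monotone DNF.
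\end{theorem}

The bound is $s^{1/2+o(1)}$ whenever $\eps\geq s^{-o(1)}$, and for every fixed $\delta>0$ it is at most
$s^{1/2+\delta}\cdot\poly(1/\eps)$. Our second result shows that the absence of negations is essential.

\begin{theorem}\label{thm:lower}
There is a constant $C$ such that for infinitely many $s$, every tester for $s$-term DNFs with
$\eps=(\log s)^{-C}$ makes at least $s/(\log s)^{C}$ queries. The tester may be adaptive and have two-sided error,
and the bound holds already for functions of $\log s+O(\log\log s)$ variables.
\end{theorem}

For this value of $\eps$, Theorem~\ref{thm:lower} matches Theorem~\ref{thm:bshouty} up to logarithmic factors.
It rules out $s^{1-\delta}\cdot\poly(1/\eps)$ queries for general DNFs for every $\delta>0$.
We do not know whether the exponent $1/2$ in Theorem~\ref{thm:upper} is optimal, or whether Theorem~\ref{thm:lower} extends to constant $\eps$.

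Our tester adapts the two-step scheme of the unateness tester of Khot and Shinkar~\cite{KS}.
They use binary search to add influential coordinates to a set until the set accounts for the function,
and then they fix all remaining coordinates at random.
We apply both steps at a single random input $x$ with $f(x)=1$.
Binary search adds coordinates to a set $T$ until $T$ accounts for the value $f(x)$, so that $T$ is a term satisfied by $x$.
We then assign the coordinates outside $T$ at random, repeat the search, and estimate the probability $q$ that it returns $T$ again.
The fraction of all inputs that lead to $T$ is $2^{-|T|}q$. Averaging the reciprocal of this fraction over $x$
counts the terms without listing them.

Estimating $q$ takes about $1/q$ samples, and $q$ can be tiny when the terms overlap heavily.
The main point of the analysis is that, for most $x$, the value $q$ is not much smaller than $2^{-|T|}$.
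Since also $2^{-|T|}q$ is not much smaller than $1/s$ for most $x$, we get that $1/q$ is at most about $\sqrt{s}$.

Several ingredients are borrowed. Shrinking a positive input to a term is classical in learning~\cite{Angluin}.
Random blocks of variables and dictator tests are used in~\cite{PRS}, and binary search over blocks in~\cite{Blais}.
Charging an input to the first term it satisfies is the idea of~\cite{KLM},
and counting by averaging reciprocal probabilities appears in~\cite{CR}.
Our bound on $q$ is a relative of Tuza's inequality for set pairs~\cite{Tuza}, and of the
compression theorem of Lovett, Wu and Zhang~\cite{LWZ}, which also studies first satisfied terms.
The lower bound starts from the linear systems of~\cite{BOT}. It passes through the reduction from covering problems to DNF minimization
of~\cite{AHMPS}, which we make nearly size-preserving by routing a graph through the hypercube as in~\cite{VB}.

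\section{Preliminaries}\label{sec:prelim}

Logarithms are to base $2$ unless written as $\ln$.

\begin{definition}
Let $\mu_p$ be the distribution on the hypercube in which each bit is independently $1$ with probability $p$, and let $\mu=\mu_{1/2}$.
For Boolean functions $f,g$ let $\dist(f,g)=\mu(\{x: f(x)\neq g(x)\})$.
A function is \emph{$\eps$-far} from a class if its distance from each member is at least $\eps$.
\end{definition}

\begin{definition}
We identify a monotone term with its set of variables $T\seq[n]$. An input $x$ \emph{satisfies} $T$ if $x_i=1$ for all $i\in T$.
The empty term is the constant $1$, and the empty DNF is the constant $0$.
A \emph{dictator} is a function of the form $y\mapsto y_i$.
A set $D\seq\{0,1\}^k$ is a \emph{down-set} if it is closed under changing ones to zeros.
\end{definition}

Distinct dictators are at distance $1/2$, so a function is within distance $1/10$ of at most one of them.

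\begin{proposition}[\cite{BGS,PRS}]\label{prop:dict}
Let $d:\{0,1\}^k\to\{0,1\}$ and $\rho\in(0,1/2)$. Each of the following procedures makes $O(\log(1/\rho))$ queries to $d$.
\begin{enumerate}
\item A \emph{dictator test} always accepts a dictator. It rejects with probability at least $1-\rho$ if $d$ is at distance more than $1/10$ from every dictator.
\item A \emph{read} at a point $y$ returns $y_i$ with probability at least $1-\rho$ if $d$ is within distance $1/10$ of the $i$'th dictator.
It never errs if $d$ equals this dictator.
\end{enumerate}
\end{proposition}

A read is the majority of $d(y\oplus u)\oplus d(u)$ over independent uniform strings $u$. It does not reveal the index $i$.
The next inequality is standard (see~\cite[Chapter 2]{Grimmett}), and we include its short proof.

\begin{proposition}\label{prop:down}
If $D\seq\{0,1\}^k$ is a down-set with $\mu(D)=2^{-m}$, and $0<p\leq 1/2$, then $\mu_p(D)\geq(1-p)^m$.
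\end{proposition}

\begin{proof}
Define $\alpha\in(0,1]$ by $1-p=2^{-\alpha}$. We show that $\mu_p(D)\geq\mu(D)^\alpha$ for every down-set, by induction on $k$.
The cases $k=0$ and $D=\emptyset$ are trivial. Otherwise, let $a\geq b$ be the uniform measures of the sections of $D$ at $x_k=0$ and $x_k=1$.
Then $a>0$, and by induction $\mu_p(D)\geq(1-p)a^\alpha+pb^\alpha$. Writing $u=(b/a)^\alpha\in[0,1]$, it remains to check that
\[
(1-p)+pu\ \geq\ 2^{-\alpha}\,(1+u^{1/\alpha})^{\alpha}.
\]
The right side is a multiple of the $\ell_{1/\alpha}$ norm of $(1,u)$, so it is convex in $u$.
The left side is linear, and the two sides agree at $u=0$ and at $u=1$.
\end{proof}

\section{Proof of Theorem~\ref{thm:upper}}\label{sec:upper}

Throughout this section we use the parameters
\begin{gather*}
\gamma=\eps/14,\qquad w=\ceil{\log(s/\gamma^2)},\qquad \Delta=\sqrt{8w\ln(1/\gamma)},\qquad M=2^{w/2+\Delta},\\
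r=10s^2(w+1)^2,\qquad N=\ceil{36M\gamma^{-2}\ln(1/\gamma)},\qquad \rho=\frac{\gamma^2}{w(N+1)}.
\end{gather*}

To avoid any dependence on $n$, the tester picks a random map $h:[n]\to[r]$ and works with the \emph{blocks} $I_b=h^{-1}(b)$.
For $B\seq[r]$, let $x|_B$ be the string that agrees with $x$ on the blocks in $B$ and is zero elsewhere.

The subroutine \textsf{Find a term} receives an input with $f(x)=1$ and looks for a set $B$ of at most $w$ blocks with $f(x|_B)=1$.
It maintains the invariant $f(x|_{B\cup[t]})=1$. Hence each binary search starts with the value $0$ at $j=0$ and the value $1$ at $j=t$,
and it succeeds whether or not $f$ is monotone. The subroutine is deterministic. We denote its output by $\beta(x)$,
and we set $\beta(x)=\bot$ when $f(x)=0$.

\begin{algorithm}[ht]
\begin{algorithmic}[1]
\Procedure{Find a term}{$f,x$}
\State $B\gets\emptyset$, \ $t\gets r$
\While{$f(x|_B)=0$}
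\State \textbf{if} $|B|=w$ \textbf{then return} $\bot$
\State Find by binary search $j\in[t]$ with $f(x|_{B\cup[j-1]})=0$ and $f(x|_{B\cup[j]})=1$
\State $B\gets B\cup\{j\}$, \ $t\gets j-1$
\EndWhile
\State \Return $B$
\EndProcedure
\end{algorithmic}
\end{algorithm}

Next we turn a set of blocks into a term. For $b\in B$ and $y\in\{0,1\}^{I_b}$, let $d_{B,b}(y)$ be the value of $f$ on the string that
equals $y$ on $I_b$, is all ones on the other blocks of $B$, and is zero elsewhere.
Call $B$ \emph{decodable} if $|B|\leq w$ and each $d_{B,b}$ is within distance $1/10$ of a dictator.
In this case let $T_B$ be the set of these $|B|$ dictator variables, and define
\[
C_B=\{x: x\text{ satisfies }T_B\},\qquad Z_B=\{x\in C_B:\beta(x)=B\},\qquad q_B=|Z_B|/|C_B|.
\]
The sets $Z_B$ are pairwise disjoint, and $\mu(Z_B)=2^{-|B|}q_B$.

The tester never learns $T_B$, but it has all the access to $T_B$ that it needs.
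A read of $d_{B,b}$ at $x_{I_b}$ gives the bit of $x$ at the variable of $T_B$ in block $b$.
To \emph{sample from $C_B$}, take a uniform string, perform this read for each $b\in B$, and complement the whole block $I_b$ whenever the result is $0$.
If the reads are correct, the outcome is uniform in $C_B$.
All dictator tests and reads use the error parameter $\rho$.

The subroutine \textsf{Sample a weight} estimates $1/(s\mu(Z_B))$ for the set $B$ found at a random input.
Whenever something looks wrong it returns $1/\gamma$, which is its largest possible value.

\begin{algorithm}[ht]
\begin{algorithmic}[1]
\Procedure{Sample a weight}{$f$}
\State Pick $x\in\{0,1\}^n$ uniformly; \textbf{if} $f(x)=0$ \textbf{then return} $0$
\State $B\gets\beta(x)$; \textbf{if} $B=\bot$ \textbf{then return} $1/\gamma$
\State Run the dictator test on each $d_{B,b}$; \textbf{if} one rejects \textbf{then return} $1/\gamma$\label{line:dict}
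\State Read each $d_{B,b}$ at $x_{I_b}$; \textbf{if} one gives $0$ \textbf{then return} $1/\gamma$
\State Sample $x^1,\dots,x^N$ from $C_B$; \textbf{if} some $f(x^j)=0$ \textbf{then return} $1/\gamma$
\State $\hat q\gets|\{j:\beta(x^j)=B\}|/N$; \textbf{if} $\hat q<1/(2M)$ \textbf{then return} $1/\gamma$
\State \Return $\min\{1/\gamma,\ 2^{|B|}/(s\hat q)\}$
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[ht]
\begin{algorithmic}[1]
\Procedure{Monotone DNF tester}{$f$}
\State Pick $h:[n]\to[r]$ uniformly at random
\State Run \textsf{Sample a weight}$(f)$ independently $R=\ceil{2\gamma^{-4}}$ times, with this $h$
\State Accept if and only if the average of the results is at most $1+6\gamma$
\EndProcedure
\end{algorithmic}
\end{algorithm}

For a fixed $h$, let $Y$ be the output of \textsf{Sample a weight}.
Let $Y^*$ be the output of its \emph{ideal version}, in which line~\ref{line:dict} returns $1/\gamma$ exactly when $B$ is not decodable,
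and all reads are correct.
Run the two versions with the same random strings. If $B$ is not decodable, then $Y=1/\gamma$ with probability at least $1-\rho$.
If $B$ is decodable, then $Y\in\{Y^*,1/\gamma\}$ unless one of at most $w(N+1)$ reads errs.
Thus $\Pr[Y<Y^*]\leq\gamma^2$, and
\begin{equation}\label{eq:ideal}
\E[Y]\geq\E[Y^*]-\gamma .
\end{equation}

The analysis consists of four claims. The first one is the source of the exponent $1/2$.

\begin{claim}\label{claim:first}
Let $T_1,T_2,\dots$ be a list of at most $s$ monotone terms. Let $Z_j$ be the set of inputs that satisfy $T_j$ and no earlier term,
and let $q_j=2^{|T_j|}\mu(Z_j)$. Call $j$ \emph{bad} if $|T_j|>w$ or $q_j<1/M$. Then
\[
\sum_{j\text{ bad}}\mu(Z_j)\leq 2\gamma^2 .
\]
\end{claim}

\begin{proof}
The indices with $\mu(Z_j)<2^{-w}$ contribute at most $s2^{-w}\leq\gamma^2$, and they include all $j$ with $|T_j|>w$.
Let $J$ be the set of remaining bad indices, and assume that it is not empty.
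For $j\in J$ write $t_j=|T_j|$ and $q_j=2^{-m_j}$. Then $t_j+m_j\leq w$ and $m_j>w/2+\Delta$. Consequently
\[
t_j\leq w/2,\qquad m_j-t_j\geq2\Delta,\qquad \Delta\leq w/2 .
\]

We now measure the sets $Z_j$ under a smaller bias. Let $\eta=\Delta/(2w)\leq1/4$ and $p=(1-\eta)/2$.
An input lies in $Z_j$ if and only if it satisfies $T_j$ and its other coordinates lie in a certain down-set,
whose uniform measure is $q_j$. By Proposition~\ref{prop:down},
\[
\mu_p(Z_j)\ \geq\ p^{t_j}(1-p)^{m_j}\ =\ \mu(Z_j)\,(1-\eta^2)^{t_j}(1+\eta)^{m_j-t_j}.
\]
Using $\ln(1-\eta^2)\geq-2\eta^2$ and $\ln(1+\eta)\geq\eta/2$, we obtain
\[
\mu_p(Z_j)\ \geq\ \mu(Z_j)\,e^{\eta\Delta-\eta^2w}\ =\ \mu(Z_j)\,e^{\Delta^2/(4w)}\ =\ \mu(Z_j)/\gamma^2 .
\]
The sets $Z_j$ are disjoint, so their $\mu_p$-measures add up to at most $1$. Hence $\sum_{j\in J}\mu(Z_j)\leq\gamma^2$.
\end{proof}

\begin{claim}\label{claim:sample}
Let $B$ be decodable, let $x^1,\dots,x^N$ be independent and uniform in $C_B$, and let $\hat q$ be the fraction of them that lie in $Z_B$.
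Each of the following holds with probability at least $1-\gamma^2$.
\begin{enumerate}
\item If $q_B\geq1/(4M)$, then $|\hat q-q_B|\leq\gamma q_B$.
\item If $q_B<1/(4M)$, then $\hat q<1/(2M)$.
\item If $q_B\geq1/(4M)$ and $\Pr_{x\in C_B}[f(x)=0]\geq\gamma q_B$, then some $f(x^j)=0$.
\end{enumerate}
\end{claim}

\begin{proof}
By the Chernoff bound, the first item fails with probability at most $2e^{-\gamma^2Nq_B/3}\leq2\gamma^3\leq\gamma^2$.
The second follows by comparison with the case $q_B=1/(4M)$.
The third fails with probability at most $e^{-\gamma q_BN}\leq\gamma^2$.
\end{proof}

\begin{claim}\label{claim:complete}
If $f$ is an $s$-term monotone DNF, then with probability at least $0.95$ over $h$ we have $\E[Y]\leq1+5\gamma$.
\end{claim}

\begin{proof}
We may assume that no term of $f$ contains another. Call a term \emph{short} if it has at most $w$ variables.
Mark all variables of each short term, and $w+1$ variables of each other term.
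At most $s(w+1)$ variables are marked, so $h$ is injective on them with probability at least $0.95$. Assume that it is.
Then a term $T$ is short if and only if $|h(T)|\leq w$, and in that case $|h(T)|=|T|$.

Let $T$ be short and let $B=h(T)$. If a term $T'$ has $h(T')\seq B$, then $T'$ is short, so all its variables are marked.
By injectivity $T'\seq T$, and hence $T'=T$.
So $T$ is the only term with $h(T)\seq B$, and $f$ equals the conjunction $T$ on all strings that vanish outside the blocks of $B$.
It follows that every $d_{B,b}$ is exactly a dictator, and that $T_B=T$.

Order the subsets $B\seq[r]$ by the value of $\sum_{b\in B}2^b$.
List the terms as $T_1,T_2,\dots$ according to the order of the sets $h(T_j)$, breaking ties arbitrarily,
and define $Z_j$ and $q_j$ as in Claim~\ref{claim:first}.
Let $x\in Z_j$ and $A=h(T_j)$. We have $f(x|_B)=1$ if and only if $B\supseteq h(T)$ for some term $T$ satisfied by $x$.
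Therefore $A$ is the first set in our order with $f(x|_A)=1$.

We show by induction that \textsf{Find a term} collects the elements of $A$ in decreasing order.
Suppose that its current set $B\neq A$ consists of the elements of $A$ larger than $t$, and let $a=\max(A\setminus B)$.
The sets $B$ and $B\cup[a-1]$ precede $A$, while $B\cup[a]$ contains $A$.
Hence $f(x|_B)=f(x|_{B\cup[a-1]})=0$ and $f(x|_{B\cup[a]})=1$. As $f$ is monotone, the binary search returns $a$.
We conclude that $\beta(x)=h(T_j)$ if $T_j$ is short, and $\beta(x)=\bot$ otherwise.

Thus for short $T_j$ and $B=h(T_j)$ we have $Z_B=Z_j$ and $q_B=q_j$.
All dictator tests accept, all reads are correct, and $f=1$ throughout $C_B$.
Suppose that $x\in Z_j$ and $j$ is not bad. By Claim~\ref{claim:sample}, with probability at least $1-\gamma^2$ we get
$\hat q\geq(1-\gamma)q_j\geq1/(2M)$, and then $Y\leq1/((1-\gamma)s\mu(Z_j))$.
In all other cases with $f(x)=1$ we use $Y\leq1/\gamma$. By Claim~\ref{claim:first},
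\[
\E[Y]\ \leq\ \frac{2\gamma^2+\gamma^2}{\gamma}+\sum_{j\text{ not bad}}\frac{\mu(Z_j)}{(1-\gamma)s\mu(Z_j)}
\ \leq\ 3\gamma+\frac1{1-\gamma}\ \leq\ 1+5\gamma. \qedhere
\]
\end{proof}

\begin{claim}\label{claim:sound}
Let $f$ and $h$ be arbitrary. If $\E[Y]\leq1+7\gamma$, then $f$ is within distance $13\gamma$ of an $s$-term monotone DNF.
\end{claim}

\begin{proof}
Let $\G$ be the family of decodable sets $B$ that satisfy
\[
q_B\geq\frac1{4M},\qquad \Pr_{x\in C_B}[f(x)=0]<\gamma q_B,\qquad \mu(Z_B)\geq\frac{\gamma}{s},
\]
and let $L=f^{-1}(1)\setminus\bigcup_{B\in\G}Z_B$. We bound $Y^*$ from below, conditioned on the input $x$ that the subroutine picks.

If $x\in Z_B$ with $B\in\G$, then with probability at least $1-\gamma^2$ we have $\hat q\leq(1+\gamma)q_B$.
Since $s\mu(Z_B)\geq\gamma$, this gives $Y^*\geq1/((1+\gamma)s\mu(Z_B))$. Hence $\E[Y^*\mid x]\geq(1-\gamma)/(s\mu(Z_B))$.

Now let $x\in L$. If $x$ lies in no set $Z_B$, then $Y^*=1/\gamma$.
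Otherwise $x\in Z_B$ for a decodable $B$ that violates one of the three conditions.
Consider the first condition that it violates, and apply item 2, 3 or 1 of Claim~\ref{claim:sample}, respectively.
In each case $Y^*\geq1/((1+\gamma)\gamma)$ with probability at least $1-\gamma^2$. Hence $\E[Y^*\mid x]\geq(1-\gamma)/\gamma$.

Combining these bounds with~\eqref{eq:ideal},
\[
(1-\gamma)\left(\frac{|\G|}{s}+\frac{\mu(L)}{\gamma}\right)\ \leq\ \E[Y^*]\ \leq\ 1+8\gamma .
\]
As $\gamma\leq1/10$, it follows that $|\G|\leq(1+10\gamma)s$ and $\mu(L)\leq2\gamma$.

Keep the $s$ sets $B\in\G$ with the largest values of $\mu(Z_B)$, or all of $\G$ if $|\G|\leq s$,
and let $F$ be the OR of the corresponding terms $T_B$.
The discarded sets are the lightest ones and form at most a $10\gamma$ fraction of $\G$, so their total measure $\sum\mu(Z_B)$ is at most $10\gamma$.
Therefore $\Pr[f=1,F=0]\leq12\gamma$. In the other direction,
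\[
\Pr[f=0,F=1]\ \leq\ \sum_{B\in\G}\mu(C_B)\cdot\gamma q_B\ =\ \gamma\sum_{B\in\G}\mu(Z_B)\ \leq\ \gamma. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Since $0\leq Y\leq1/\gamma$, Hoeffding's inequality shows that the average of $R$ runs exceeds $\E[Y]+\gamma$
with probability at most $e^{-2R\gamma^4}<0.02$. The same bound holds for being at most $\E[Y]-\gamma$.
By Claim~\ref{claim:complete}, an $s$-term monotone DNF is accepted with probability at least $0.93$.
If $f$ is $\eps$-far from the class, then $\E[Y]>1+7\gamma$ for every $h$, by Claim~\ref{claim:sound} and since $13\gamma<\eps$.
So $f$ is rejected with probability at least $0.98$.

It remains to count queries. Both $\log r$ and $\log(1/\rho)$ are $O(w)$.
One run of \textsf{Sample a weight} calls \textsf{Find a term} at most $N+1$ times, at a cost of $O(w^2)$ each.
It also performs $O(wN)$ dictator tests and reads, at a cost of $O(w)$ each.
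The total is therefore $O(RNw^2)=O(Mw^3/\gamma^6)$. The stated bound follows from
$M\leq 2^{\Delta}\sqrt{2s}/\gamma$ and $\Delta=O\big(\sqrt{\log s\,\log(1/\eps)}+\log(1/\eps)\big)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:lower}}\label{sec:lower}

We encode a linear system as a graph, and the graph as a truth table that is only slightly larger than the system.
The linear system is provided by the following result.

\begin{theorem}[\cite{BOT}]\label{thm:BOT}
There are constants $\alpha>0$ and $K$ such that for infinitely many $\nu$ there is a matrix $A\in\mathbb{F}_2^{8\nu\times\nu}$ with
three ones in each row and at most $K$ ones in each column, in which every set of at most $\alpha\nu$ rows is linearly independent.
\end{theorem}

Fix such a matrix with $\nu$ large, and let $\ell=\ceil{\log\nu}$.
Call $c\in\mathbb{F}_2^{8\nu}$ \emph{satisfiable} if $c=A\sigma$ for some $\sigma$.
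Call it \emph{far} if every $A\sigma$ differs from $c$ in at least $2\nu$ coordinates.
By Hoeffding's inequality, a uniform $c$ is far with probability at least $1-2^\nu e^{-\nu}$.

We first apply the textbook reduction to vertex cover. The graph $G$ has two adjacent vertices $(v,0),(v,1)$ for each variable $v$.
For each equation $e$, with variables $v_1,v_2,v_3$, and each $a\in\{0,1\}^3$, it has a triangle whose $i$'th vertex is joined to $(v_i,1-a_i)$.
These six edges form the \emph{gadget} $(e,a)$. The subgraph $G_c$ keeps the $\nu$ variable edges and the $32\nu$ gadgets with $a_1+a_2+a_3\neq c_e$ in $\mathbb{F}_2$.
It has $193\nu$ edges.
Replace every edge of $G$ by a path with $2\ell+1$ edges. Call the resulting graph $H$, and let $H_c$ be the subgraph that comes from $G_c$.
The graph $H$ has no triangles, and its degrees are at most the constant $d=4K+1$.
Write $\vc$ for the minimum size of a vertex cover, and let $\tau=65\nu+193\nu\ell$.

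\begin{claim}\label{claim:vc}
If $c$ is satisfiable then $\vc(H_c)\leq\tau$. If $c$ is far then $\vc(H_c)\geq\tau+2\nu/K$.
\end{claim}

\begin{proof}
Replacing an edge by a path with three edges increases $\vc$ by exactly one, so $\vc(H_c)=\vc(G_c)+193\nu\ell$.

Suppose that $c=A\sigma$, and choose the vertices $(v,\sigma_v)$. In each gadget of $G_c$ this covers at least one of the three edges leaving the triangle.
Two vertices of the triangle then cover the rest of the gadget. Hence $\vc(G_c)\leq\nu+64\nu$.

Suppose that $c$ is far, and take any cover of $G_c$. It has at least one vertex for each variable and at least two in each triangle.
Its size is thus at least $65\nu+D_1+D_2$, where $D_1$ counts the variables with both vertices chosen and $D_2$ counts the triangles with all three chosen.
Pick $\sigma$ so that each $(v,\sigma_v)$ is in the cover.
If $\sigma$ violates $e$, then $G_c$ contains the gadget $(e,a)$ with $a_i=\sigma_{v_i}$, whose triangle is joined to the vertices $(v_i,1-\sigma_{v_i})$.
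So either some $v_i$ is counted in $D_1$, or the triangle is counted in $D_2$. This gives $KD_1+D_2\geq2\nu$.
\end{proof}

Next we place $H$ in the hypercube. The placement does not depend on $c$. Below, $|y-y'|$ denotes Hamming distance.

\begin{claim}\label{claim:route}
There is a map $\phi:V(H)\to\{0,1\}^\ell$ that sends adjacent vertices to points at distance at most $1$, and under which every point has $O(\ell^2)$ preimages.
\end{claim}

\begin{proof}
Map the vertices of $G$ independently and uniformly at random. On the path that replaces an edge $uv$,
give the $j$'th inner vertex its first $\min\{j,\ell\}$ bits from $\phi(v)$ and its other bits from $\phi(u)$.
Adjacent vertices then differ in at most one bit.

Split the edges of $G$ into $O(1)$ matchings. Group the inner vertices by their matching and their index $j$, and let $V(G)$ be one more group.
Each of these $O(\ell)$ groups is mapped to $O(2^\ell)$ independent uniform points.
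By the Chernoff bound, a given point is hit $O(\ell)$ times by a given group, except with probability $2^{-3\ell}$.
A union bound over the points and the groups completes the proof.
\end{proof}

For each edge $g$ of $H$, fix one endpoint and call its image the \emph{position} $\phi(g)$ of $g$.
For each vertex $v$, let $Q_v$ be the smallest subcube of $\{0,1\}^\ell$ that contains the positions of the edges at $v$. Its dimension is at most $d$.

Color the edges of $H$ greedily with $\chi=\poly(\ell)$ colors, so that distinct edges whose positions are within distance $2d+1$ get distinct colors.
Assign to each color a string in $\{0,1\}^t$, so that no color's string is coordinatewise at most the OR of the strings of $d$ or fewer other colors.
Uniformly random strings fail with probability at most $\chi^{d+1}(1-2^{-d-1})^t$, so we can take $t=O(\log\ell)$.
Let $\tg(g)$ be the string of the color of $g$, and define
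\[
z_g=(\phi(g),\tg(g)),\qquad
S_v=Q_v\times\Big\{u\in\{0,1\}^t: u\leq\bigvee_{g\ni v}\tg(g)\Big\},\qquad
U=\bigcup_v S_v .
\]
The points $z_g$ are distinct. Each $S_v$ is a subcube, and it contains $z_g$ for every edge $g$ at $v$.

\begin{claim}\label{claim:local}
Let $S$ be a subcube of $\{0,1\}^{\ell+t}$ that contains $z_g$ and $z_{g'}$.
Suppose that every $(y,u)\in S$ with $|y-\phi(g)|\leq d+1$ belongs to $U$. Then $g$ and $g'$ share an endpoint.
\end{claim}

\begin{proof}
We use the following observation for any edge $g_0$: if $(y,u)\in S_v$, $u\geq\tg(g_0)$ and $|y-\phi(g_0)|\leq d+1$, then $g_0$ is an edge at $v$.
Indeed, by the choice of the strings, some edge $g_1$ at $v$ has the color of $g_0$.
Both $y$ and $\phi(g_1)$ lie in $Q_v$, so $|\phi(g_0)-\phi(g_1)|\leq2d+1$. Hence $g_0=g_1$.

If $|\phi(g)-\phi(g')|\geq d+1$, then $S$ contains a point $(y,\tg(g))$ with $|y-\phi(g)|=d+1$, and this point lies in some $S_v$.
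By the observation $g$ is an edge at $v$. Then $y$ and $\phi(g)$ both lie in $Q_v$, which is impossible because $Q_v$ has dimension at most $d$.

So $|\phi(g)-\phi(g')|\leq d$. The point $(\phi(g),\tg(g)\vee\tg(g'))$ lies in $S$, and hence in some $S_v$.
By the observation, both $g$ and $g'$ are edges at $v$.
\end{proof}

We can now define the hard functions, on $n=\ell+t+2$ variables. Let $X_c=\{z_g: g\in E(H_c)\}$.
Let $\pr(z)=01$ if $z$ has even weight, and $\pr(z)=10$ otherwise. For $z\in\{0,1\}^{\ell+t}$ and $a\in\{0,1\}^2$, set
\[
f_c(z,a)=1\quad\Longleftrightarrow\quad
\big(z\in U\text{ and }a=11\big)\ \text{ or }\ \big(z\in U\setminus X_c\text{ and }a=\pr(z)\big).
\]
Let $s=|U\setminus X_c|+\tau$. This number does not depend on $c$, because all the graphs $H_c$ have the same number of edges.

\begin{claim}\label{claim:gap}
If $c$ is satisfiable, then $f_c$ is an $s$-term DNF. If $c$ is far, then $f_c$ is $(1/\poly(\ell))$-far from every $s$-term DNF.
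\end{claim}

\begin{proof}
We view terms as subcubes. For satisfiable $c$, take the subcubes $\{z\}\times\{\pr(z),11\}$ for $z\in U\setminus X_c$,
and the subcubes $S_v\times\{11\}$ for $v$ in a minimum vertex cover of $H_c$.
Their union is $f_c^{-1}(1)$, and by Claim~\ref{claim:vc} there are at most $s$ of them.

Let $c$ be far, and let $F$ be an $s$-term DNF that differs from $f_c$ on exactly $\Gamma$ inputs.
The \emph{test points} of the first kind are $(z,\pr(z))$ for $z\in U\setminus X_c$, and those of the second kind are $(z,11)$ for $z\in X_c$.
A test point $(y,u,a)$ is \emph{spoiled} if $F$ and $f_c$ differ at some $(y',u',a')$ with $|y-y'|\leq d+1$.
Each $y$ has at most $2^t$ test points, so the number of spoiled test points is at most $P=2^t(\ell+1)^{d+1}\Gamma$.
Every unspoiled test point lies in a term of $F$.

Consider a term that contains an unspoiled test point $(z,\pr(z))$ of the first kind.
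The functions $F$ and $f_c$ agree on all neighbors of this point, and the only neighbor on which $f_c$ is $1$ is $(z,11)$.
So the term is contained in $\{z\}\times\{\pr(z),11\}$, and it contains no other test point.

Consider any other term, and the edges $g$ of $H_c$ for which $(z_g,11)$ is unspoiled and lies in the term.
Claim~\ref{claim:local}, applied to the slice of the term at $a=11$, shows that any two of these edges share an endpoint.
Since $H$ has no triangles, they all share one endpoint.
Choose such a vertex for each of these terms, and one endpoint of each edge whose test point is spoiled. This is a vertex cover of $H_c$.

Counting the terms of both types, and using Claim~\ref{claim:vc}, we get
\[
s\ \geq\ |U\setminus X_c|+\vc(H_c)-P\ \geq\ s+2\nu/K-P .
\]
Thus $P\geq2\nu/K$. Since $2^t=\poly(\ell)$ and $2^n\leq8\nu2^t$, it follows that $\Gamma/2^n\geq1/\poly(\ell)$.
\end{proof}

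\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We have $\nu\leq s\leq\nu\cdot\poly(\ell)$ and $n=\log s+O(\log\log s)$.
Take $C$ large enough that $\eps=(\log s)^{-C}$ is at most the distance in Claim~\ref{claim:gap}, and that $s/(\log s)^C\leq\alpha\nu$.

The value $f_c(z,a)$ depends on $c$ only if $z=z_g$ for an edge $g$ on a path of some gadget $(e,a')$, and then it depends only on $c_e$.
So a query to $f_c$ can be answered by one query to $c$.
By Theorem~\ref{thm:BOT}, for uniform $\sigma$ any set of at most $\alpha\nu$ coordinates of $A\sigma$ is uniformly distributed.
Hence an adaptive algorithm with at most $\alpha\nu$ queries sees the same distribution of answers when $c=A\sigma$ as when $c$ is uniform.
By Claim~\ref{claim:gap}, a tester accepts with probability at least $2/3$ in the first case, and with probability at most $1/3+2^\nu e^{-\nu}$ in the second.
For large $\nu$ it must therefore make more than $\alpha\nu\geq s/(\log s)^C$ queries.
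\end{proof}

\end{document}
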